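\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}

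\title[Exact tensor networks for non-periodic Chern insulators]
{Compactly supported Wannier systems\\[1mm] and exact tensor networks\\[1mm] for non-periodic Chern insulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether the occupied space of a Chern insulator can be spanned by compactly supported functions, in which case its ground state is exactly a projected entangled pair state (PEPS) of finite bond dimension. For periodic systems, the no-go theorem of Dubail and Read forces such states to have power-law correlations. We prove that this obstruction disappears without periodicity. After the addition of filled orbitals, every gapped free-fermion Hamiltonian on $\Z^2$, whatever its Chern character, has arbitrarily small gapped perturbations whose ground state is an exact Gaussian PEPS, with hoppings and correlations decaying as $\eu^{-r/\log^2 r}$. We also construct such a state for the chiral $p$-wave superconductor. The decay is optimal up to the logarithm: we prove that no exponentially localized Fermi projection with non-zero Chern character, periodic or not, defines a PEPS.
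\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Localized functions spanning the occupied space of an insulator connect its spectral description with its description in position space. Two kinds of such families are in common use:
\begin{enumerate}
\item[(i)] orthonormal Wannier bases, whose elements in general have tails, and which underlie the theory of polarization and linear-scaling algorithms \cite{MYSV};
\item[(ii)] families of compactly supported functions, not required to be orthogonal. They span the flat bands of finite-range Hamiltonians \cite{CMST}, and their Slater determinants are fermionic \emph{projected entangled pair states} (PEPS) of finite bond dimension \cite{KSVC,DR}.
\end{enumerate}

For periodic systems in dimension two, both kinds are obstructed by the Chern number of the Fermi projection $P$,
\begin{equation}\label{eq:c1}
c_1(P)=\frac{1}{2\pi\iu}\int_{\T^2}\tr\big(P(k)[\partial_1P(k),\partial_2P(k)]\big)\,dk .
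\end{equation}
An exponentially localized Wannier basis exists if $c_1(P)=0$, and otherwise no periodic Wannier basis has finite second moments \cite{Th,BPCM,MPPT}. As for (ii), Dubail and Read \cite{DR} proved that an analytic Bloch bundle generated by compactly supported functions is Chern trivial, and Read \cite{Re} extended the result to all symmetry classes. PEPS with non-zero Chern number do exist \cite{WTSC,DR}, but their correlations decay only as a power of the distance. These results are the main reason for the expectation that no gapped chiral state is exactly a PEPS of finite bond dimension. We refer to \cite{CPSV} for a review of this problem.

The first obstruction does not depend on periodicity. Marcelli, Moscolari and Panati \cite{MMP} proved that a well-localized generalized Wannier basis forces the Chern character $C(P)$, the non-periodic counterpart of \eqref{eq:c1}, to vanish, and they conjectured the converse. Lu and Stubbs \cite{LS} weakened the localization hypothesis, and Bols \cite{Bo} recently proved the conjecture on the lattice. It is natural to ask whether the second obstruction is equally robust.

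In this paper we show that it is not, and we locate the decay rate at which it returns. Let $P$ be any exponentially localized projection on $\ell^2(\Z^2)\otimes\C^N$, let $\delta>0$, and let $\Id$ be the identity on a suitable finite number of additional orbitals per site. We construct a projection $\tP$ with
\[
\norm{\tP(x,y)-(P\oplus\Id)(x,y)}\le\delta\,\eu^{-w(|x-y|)},\qquad w(r)=\frac{r}{\log^2(r+\eu^3)},
\]
whose range is the closed span of functions with supports of \emph{uniformly bounded} diameter (Theorem \ref{thm:main}). Hence every free-fermion quantum Hall phase contains gapped ground states which are exact PEPS (Corollary \ref{crl:peps}), and so does the chiral $p$-wave phase (Theorem \ref{thm:pwave}). Interactions with this decay are the standard ones in the theory of gapped phases, being those that generate the quasi-adiabatic flow \cite{BMNS}. In the opposite direction, we prove that exponential decay is incompatible with a PEPS representation when $C(P)\neq0$, with no periodicity assumption and for arbitrary, not necessarily Gaussian, tensors (Theorem \ref{thm:nogo}).

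Our tensors depend on the site and our Hamiltonians are not of finite range. For states spanned by compactly supported functions neither feature can be avoided, by Theorem \ref{thm:nogo} and Remark \ref{rmk:periodic}. We do not decide whether an \emph{interacting} chiral state with exponentially decaying correlations can be a PEPS.

\subsection{Further references}
Our construction combines several known ideas. Its starting point is the pairing function $1/(x-y)$ of Read and Green \cite{RG}, which also appears in lattice Laughlin states \cite{TNCS}. We replace it by a kernel taken from the fast multipole method \cite{GR}, with an expansion order that increases with the scale, as in Sauter's variable order method \cite{Sa}. Barthel, Kliesch and Eisert \cite{BKE} observed that a planar multiscale network of bounded bond dimension can be laid out as a PEPS. Multiscale networks for chiral states were studied by Swingle and McGreevy \cite{SM}, and Li and Mong \cite{LM} showed that their bond dimension must grow with the scale. The point of the present paper is that it may grow almost linearly, in number of modes, at no cost for the PEPS, and that this growth makes the truncation errors a quasi-local deformation of the state. The proof of Theorem \ref{thm:nogo} is inspired by the convexity of Ronkin functions \cite{PR} and by the bound of the Berry curvature by the quantum metric \cite{Roy}. Other obstructions to localization without periodicity are found in \cite{LT,RP}, and for interacting commuting-projector models in \cite{KF}.

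\section{Setting and fundamental concepts}

We work in $\Hi_N=\ell^2(\Z^2)\otimes\C^N$ and identify $\Z^2$ with $\Z+\iu\Z\subset\C$. The blocks of an operator $A:\Hi_N\to\Hi_{N'}$ are denoted by $A(x,y)$. The multiplication by the indicator function of a set $\Lambda$ is $\chi_\Lambda$, and $\Lambda_L=[-L,L]^2\cap\Z^2$. Projections are orthogonal. An operator is \emph{exponentially localized} if $\norm{A(x,y)}\le C\eu^{-\beta|x-y|}$ for some $C,\beta>0$.

\begin{dfn}[Admissible weight]
A continuous, concave, non-decreasing function $w:[0,\infty)\to[0,\infty)$ is an \emph{admissible weight} if $w(0)=0$, $w(r)/\log r\to\infty$ as $r\to\infty$, and
\begin{equation}\label{eq:ingham}
\int_1^\infty\frac{w(r)}{r^2}\,dr<\infty .
\end{equation}
An operator $A$ is \emph{$w$-localized} if
\[
\norm{A}_w:=\sum_{v\in\Z^2}\eu^{w(|v|)}\sup_{x\in\Z^2}\norm{A(x+v,x)}<\infty .
\]
\end{dfn}

Examples are $w(r)=r^\alpha$ with $0<\alpha<1$, and $w(r)=r/\log^2(r+\eu^3)$. An admissible weight is subadditive, and satisfies $w(r)=o(r)$ and $\sum_n2^{-n}w(2^n)<\infty$. Hence $\norm{\cdot}_w$ is a complete submultiplicative norm, which dominates the operator norm and is finite on exponentially localized operators. We will repeatedly use the following stability property.

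\begin{lemma}\label{lem:range}
Let $\Pi$ be a $w$-localized projection and $\delta>0$. There is $\eta>0$, depending only on $\delta$ and on an upper bound for $\norm{\Pi}_w$, with the following property. If $\norm{AA^*-\Pi}_w<\eta$ and $\norm{A\psi}\ge\frac12\norm\psi$ on $(\ker A)^\perp$, then $\Ran A$ is closed and the projection $\Pi'$ onto it satisfies $\norm{\Pi'-\Pi}_w<\delta$.
\end{lemma}

\begin{proof}
For $\eta<\frac14$, the non-zero spectrum of $AA^*$ is within $\eta$ of $1$. Thus $\Pi'$ is the Riesz projection of $AA^*$ for the circle $|\zeta-1|=\frac12$. On this circle, expand $(\zeta-AA^*)^{-1}$ in a Neumann series around $(\zeta-\Pi)^{-1}=(\zeta-1)^{-1}\Pi+\zeta^{-1}(\Id-\Pi)$, in the norm $\norm\cdot_w$.
\end{proof}

\subsection{Wannier systems and tensor networks: a short review}

The next definition is a non-periodic version of the Wannier-type functions of \cite{DR,Re}.

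\begin{dfn}[Compactly supported Wannier system]
A projection $P$ on $\Hi_N$ admits a \emph{compactly supported Wannier system} (CWS) if there are $R,m_*<\infty$ and a linearly independent family $\{\varphi_{\gamma,a}\}_{\gamma\in\Z^2,\,1\le a\le m(\gamma)}$, with $0\le m(\gamma)\le m_*$, such that
\begin{enumerate}
\item[(i)] $\varphi_{\gamma,a}$ is supported in $\gamma+\Lambda_R$;
\item[(ii)] the linear span of the family is a dense subspace of $\Ran P$.
\end{enumerate}
\end{dfn}

Linear independence is no restriction, since one can enumerate a family and discard each element that lies in the span of the preceding ones.

Let $c^*(\varphi)$ denote the fermionic creation operators, $\Omega$ the Fock vacuum, and $\omega_P$ the quasi-free state in which exactly $\Ran P$ is occupied. We recall the notion of fermionic PEPS \cite{KSVC,DR}.

\begin{dfn}[PEPS]
Attach $k$ Grassmann variables to each nearest-neighbour edge of a finite set $\Lambda\subset\Z^2$. A \emph{PEPS on $\Lambda$ of bond dimension $2^k$} is a non-zero vector given by a Berezin integral
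\[
\int d\theta\prod_{x\in\Lambda}A_x\;\Omega ,
\]
where $A_x$ is an even or odd polynomial in the creation operators at $x$ and in the variables on the edges at $x$. It is \emph{Gaussian} if each $A_x$ is a product of linear forms and of the exponential of a quadratic form. A state of the infinite system is a \emph{(Gaussian) PEPS} if it is the weak-$*$ limit of the states defined by such vectors, with $k$ fixed, along a sequence $\Lambda\uparrow\Z^2$.
\end{dfn}

\begin{prop}\label{prop:cws}
If $P$ admits a CWS, then $\omega_P$ is a Gaussian PEPS.
\end{prop}

\begin{proof}
For $\varphi=\varphi_{\gamma,a}$, choose a spanning tree of the square $\gamma+\Lambda_R$ and put a Grassmann variable $\theta_e$ on each of its edges. Then
\[
\int\prod_ed\theta_e\prod_{x\in\gamma+\Lambda_R}\Big(c^*(\chi_{\{x\}}\varphi)+\sum_{e\ni x}\pm\theta_e\Big)=\pm c^*(\varphi),
\]
where $\theta_e$ enters with opposite signs at the two ends of $e$. Indeed, one of the linear factors can be replaced by the sum of all of them, which is $c^*(\varphi)$, and the integral of the others is $\pm1$. Each edge belongs to a bounded number of trees. So the Slater determinant $\prod c^*(\varphi_{\gamma,a})\,\Omega$, taken over the indices with $\gamma+\Lambda_R\subset\Lambda$, is a Gaussian PEPS with $k$ independent of $\Lambda$. It is non-zero by linear independence. The projections onto the spans of these finite families increase strongly to $P$, and the states converge to $\omega_P$ by Wick's rule.
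\end{proof}

\subsection{The Chern character}

Let $U$ be the multiplication by $x/|x|$, with value $1$ at the origin. If $P$ is a $w$-localized projection, then $[P,U]$ is compact, and $C(P)\in\Z$ is defined as the index of the pair $(P,UPU^*)$ \cite{ASS}. It is additive under direct sums, changes sign under complex conjugation, and takes the same value on two $w$-localized projections at distance less than $1$ in operator norm.

For exponentially localized $P$, this index is the Chern character studied in \cite{MMP}, and it reduces to \eqref{eq:c1} in the periodic case. Moreover, by \cite[Appendix]{EGS},
\begin{equation}\label{eq:kubo}
C(P)=2\pi\iu\,\Tr\big(P\big[[\Theta_1,P],[\Theta_2,P]\big]\big),
\end{equation}
where $\Theta_j$ is the indicator function of any half-plane $\{x_j\ge a_j\}$. These identities hold up to an overall sign convention, which plays no role here. We will use the following form of the localization dichotomy.

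\begin{thm}[Bols {\cite{Bo}}]\label{thm:bols}
Let $P$ be an exponentially localized projection on $\Hi_N$ with $C(P)=0$. Then $\Ran P$ has an orthonormal basis $\{\psi_\alpha\}$ such that $|\psi_\alpha(x)|\le C\eu^{-\beta|x-x_\alpha|}$, for some points $x_\alpha$ and some $C,\beta>0$ independent of $\alpha$.
\end{thm}

\section{Main results}

\begin{thm}[Wannier systems exist for every Chern character]\label{thm:main}
Let $P$ be an exponentially localized projection on $\Hi_N$, let $w$ be an admissible weight and let $0<\delta<1$. Then there are $N'$ and a projection $\tP$ on $\Hi_N\oplus\Hi_{N'}$ which admits a CWS and satisfies
\[
\big\|\tP-P\oplus\Id\big\|_w<\delta .
\]
In particular, $C(\tP)=C(P)$.
\end{thm}

Theorem \ref{thm:bols} is needed only to reach a prescribed $P$. The existence of a $w$-localized projection with a CWS and any given Chern character follows from Proposition \ref{prop:model} alone, and in that case each function is supported on at most two adjacent sites.

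\begin{crl}[Gapped chiral ground states which are exact PEPS]\label{crl:peps}
Let $H$ be an exponentially localized self-adjoint operator on $\Hi_N$ with $0\notin\sigma(H)$, let $w$ be an admissible weight and let $\delta>0$. Then there are $N'$ and a self-adjoint operator $\widetilde H$ on $\Hi_N\oplus\Hi_{N'}$ such that
\[
\big\|\widetilde H-H\oplus(-\Id)\big\|_w<\delta,\qquad 0\notin\sigma(\widetilde H),
\]
and whose many-body ground state is a Gaussian PEPS. The Fermi projections of $H$ and $\widetilde H$ have the same Chern character.
\end{crl}

\begin{proof}
The Fermi projection $P$ of $H$ is exponentially localized by the Combes--Thomas estimate \cite{CT}. Take $\tP$ from Theorem \ref{thm:main}, put $H'=H\oplus(-\Id)$ and
\[
\widetilde H=\tP H'\tP+(\Id-\tP)H'(\Id-\tP).
\]
Since $H'$ commutes with $P\oplus\Id$, the norm $\|\widetilde H-H'\|_w$ is at most a constant times $\|\tP-P\oplus\Id\|_w$. If the latter is small, $\widetilde H$ is negative definite on $\Ran\tP$ and positive definite on its complement. So $\tP$ is its Fermi projection, and Proposition \ref{prop:cws} applies.
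\end{proof}

The construction also works for superconductors. A pure quasi-free state of spinless fermions is described by its \emph{Bogoliubov projection}. This is the projection in $\Hi_2$ onto the pairs $(u,f)$ such that $\sum_x(u(x)c_x+f(x)c_x^*)$ annihilates the state. The chiral $p$-wave phase is the one where this projection has Chern character $\pm1$ \cite{RG}.

\begin{thm}[The chiral $p$-wave superconductor]\label{thm:pwave}
For every admissible weight $w$ there is a pure quasi-free state of spinless fermions on $\Z^2$ which is a Gaussian PEPS, and whose Bogoliubov projection $\tP$ is $w$-localized with $C(\tP)=\pm1$.
\end{thm}

This state is the gapped ground state of the quadratic Hamiltonian with $w$-localized Bogoliubov--de Gennes matrix $2\tP-\Id$. The next theorem shows that none of these results holds for a linear weight.

\begin{thm}[Exponential localization excludes a PEPS]\label{thm:nogo}
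Let $P$ be an exponentially localized projection on $\Hi_N$ with $C(P)\ne0$. Then
\begin{equation}\label{eq:rank}
\lim_{L\to\infty}\frac1L\,\rank\big(\chi_{\Lambda_L}P(\Id-\chi_{\Lambda_L})\big)=\infty .
\end{equation}
Consequently $\omega_P$ is not a PEPS, Gaussian or otherwise, and $P$ admits no CWS.
\end{thm}

\begin{rmk}[Periodic systems]\label{rmk:periodic}
The loss of periodicity in Theorem \ref{thm:main} is necessary. Suppose that $\Ran P$ is the closed span of the translates, under a sublattice of finite index, of finitely many compactly supported functions. Then the entries of $P(k)$ are quotients of trigonometric polynomials. If $P$ is $w$-localized, these entries are smooth. A smooth quotient of real-analytic functions is real-analytic, because divisibility of convergent power series can be tested in the ring of formal ones. So $P$ is exponentially localized, and $C(P)=0$ by \cite{DR} or by Theorem \ref{thm:nogo}.
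\end{rmk}

Theorems \ref{thm:main} and \ref{thm:nogo} leave open a narrow range of weights, such as $r/\log r$. We expect \eqref{eq:ingham} to be the exact threshold.

\begin{conj}
Let $w$ be concave and non-decreasing, and suppose that the integral in \eqref{eq:ingham} diverges. Then every $w$-localized projection which admits a CWS is Chern trivial.
\end{conj}

\section{Proofs}

\subsection{The proof in a nutshell}

The graph of the Cauchy kernel $G(x,y)=1/(x-y)$ is the range of an exponentially localized projection $P_0$ with Chern character $\pm1$. The field that a box of side $2^n$ receives from distant sources is holomorphic. It is therefore described by $p_n$ Taylor coefficients, up to an error exponentially small in $p_n$. Truncating at all scales, with $p_n$ proportional to $n+w(2^n)$, we obtain a kernel $\tG$ with two properties.
\begin{itemize}
\item Although $\tG-G$ decays slowly, one has $\tG=IGI^{\mathsf T}+K$ with $I-\Id$ and $K$ small in $\norm\cdot_w$. So the graph of $\tG$ is the range of a projection close to $P_0$.
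\item The relation $f=\tG u$ is equivalent to a linear system with $O(p_n)$ auxiliary unknowns for each box of side $2^n$. These can be transported along wires of length $O(2^n)$. The number of wires per site is of order $\sum_np_n2^{-n}$, which is finite by \eqref{eq:ingham}.
\end{itemize}
We promote the values on the wires to additional orbitals, with very small amplitudes. The graph then becomes the solution space of a system of nearest-neighbour equations, and the coefficient vectors of these equations form a CWS for its orthogonal complement.

\subsection{The Cauchy insulator}

Set $G(x,y)=1/(x-y)$ for $x\ne y$, and $G(x,x)=0$.

\begin{lemma}\label{lem:cauchy}
There is a translation invariant, exponentially localized projection $P_0$ on $\Hi_2$ with $\tr P_0(0,0)=1$ and $C(P_0)=\pm1$, such that $\Ran P_0$ has a dense subspace consisting of pairs $(v,Gv)$ with $v\in\ell^1(\Z^2)$.
\end{lemma}

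\begin{proof}
The function $\phi(z)=(1-\eu^{-|z|^2})/z$ is smooth, vanishes at $0$ and at infinity, and satisfies $\bar\partial\phi=\eu^{-|z|^2}$. Its Fourier transform is therefore the integrable function $\hat\phi(k)=-2\pi\iu\,\eu^{-|k|^2/4}/\kappa$, where $\kappa=k_1+\iu k_2$. Hence the $G(x,0)$ are the Fourier coefficients of
\[
\hat G(k)=\sum_{x\ne0}\eu^{-\iu k\cdot x}\frac{\eu^{-|x|^2}}{x}+\sum_{q\in2\pi\Z^2}\hat\phi(k+q)\in L^1(\T^2).
\]
This function is real-analytic on $\T^2\setminus\{0\}$, while $\kappa\hat G$ is real-analytic and non-zero near $0$. Let $P_0(k)$ be the projection onto the line spanned by $(1,\hat G(k))$ for $k\ne0$, and by $(\kappa,\kappa\hat G(k))$ near $0$. It is real-analytic on $\T^2$, so $P_0$ is exponentially localized. The transition function $\kappa$ has winding number one, so $C(P_0)=\pm1$. Each column of $P_0(k)$ has the form $(\hat v,\hat G\hat v)$ with $\hat v$ real-analytic, and this gives the last claim.
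\end{proof}

We also need to express the Cauchy kernel at arbitrary complex points through its values on the lattice. The following lemma is proved in Appendix \ref{app:tech}.

\begin{lemma}\label{lem:interp}
There are functions $b_z:\Z^2\to\C$, measurable in $z\in\C$, such that $b_z=\delta_z$ for $z\in\Z^2$, $b_{z+a}(x+a)=b_z(x)$ for $a\in\Z^2$, and $|b_z(x)|\le C\eu^{-|x-z|^2}$. Moreover, the function
\[
g(z,z')=\sum_{x,y}b_z(x)G(x,y)b_{z'}(y)
\]
is bounded, and
\[
\Big|g(z,z')-\frac1{z-z'}\Big|\le C\eu^{-|z-z'|/4}\qquad\text{for }|z-z'|\ge1 .
\]
\end{lemma}

\subsection{A hierarchical kernel}\label{sec:kernel}

A \emph{dyadic grid} is a sequence of partitions of $\Z^2$, indexed by the level $n\ge0$, into the translates by $2^n\Z^2$ of a box of $2^n\times2^n$ sites. Each box $B$ of level $n$ is required to lie in a box $\hat B$ of level $n+1$, called its parent. Grids are parametrized by pairs of $2$-adic integers, and Haar measure is a translation invariant probability measure on them.

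For a box $B$ of level $n$ with centre $c_B$, let $D_B=\{z\in\C:|z-c_B|\le2^n\}$. It contains $B$. The disc of a child of $B$ is contained in $\{|z-c_B|\le\vartheta\,2^n\}$ with $\vartheta=7/8$, because $\frac12+\frac{\sqrt2}4<\frac78$.

Two boxes of level $n$ are \emph{near} if $\norm{c_B-c_{B'}}_\infty\le2\cdot2^n$, and \emph{far} otherwise. The discs of far boxes are at distance at least $2^n$, and the parents of near boxes are near. Two sites are near, or far, at level $n$ if their boxes are. Sites which are near at level $n$ are at distance less than $5\cdot2^n$. We denote by $n(x,y)$ the largest level at which $x$ and $y$ are far, and we put $n(x,y)=-1$ if there is none.

Fix an admissible weight $w$ and set
\begin{equation}\label{eq:pn}
p_n=\big\lceil150\,(n+w(2^n))\big\rceil,\qquad\text{so that}\quad\vartheta^{p_n}\le\eu^{-20(n+w(2^n))},\quad\sum_np_n2^{-n}<\infty .
\end{equation}
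Let $n_0\ge1$ be so large that $p_n\le2^n$ for $n\ge n_0$ and $16\sum_{n\ge n_0}\vartheta^{p_n}\le1$. It will be increased later. In this subsection the constants $C$ depend neither on $n_0$ nor on the grid.

Let $B$ have level $n$, and let $h$ be holomorphic near $D_B$. Denote by $\pi_Bh$ its Taylor polynomial at $c_B$ of degree less than $p_n$. By Cauchy's estimates,
\begin{equation}\label{eq:taylor}
|h-\pi_Bh|\le8\,\vartheta^{p_n}\sup_{D_B}|h|\qquad\text{on the discs of the children of }B .
\end{equation}
We define inductively complex measures $\nu_x^n$ of total variation at most $2$, supported in the disc of the box $B$ of level $n$ that contains $x$. For $n<n_0$, and for $n=-1$, let $\nu^n_x=\delta_x$. For $n\ge n_0$, by \eqref{eq:taylor} and the Hahn--Banach theorem, the functional $h\mapsto\int(\pi_Bh-h)\,d\nu_x^{n-1}$ is represented by a measure on $D_B$ of total variation at most $16\,\vartheta^{p_n}$. We add this measure to $\nu_x^{n-1}$ to obtain $\nu_x^n$. Thus
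\begin{equation}\label{eq:nu}
\int h\,d\nu^n_x=\int\pi_Bh\,d\nu^{n-1}_x,\qquad\norm{\nu_x^n-\nu_x^{n-1}}\le16\,\vartheta^{p_n}\qquad(n\ge n_0).
\end{equation}
We make the same choices in all boxes of a given level, up to translation. Let $\nu_x=\lim_n\nu_x^n$.

For a box $B$ of level $n$, consider the space of functions on $B$
\[
V_B=\Big\{x\mapsto\int h\,d\nu_x^n\ :\ h\text{ holomorphic near }D_B\Big\}.
\]
It consists of all functions if $n<n_0$. By \eqref{eq:nu}, $\dim V_B\le p_n$ if $n\ge n_0$, and restriction maps $V_{\hat B}$ into $V_B$. Define
\[
\tG(x,y)=\iint\frac{d\nu^n_x(z)\,d\nu^n_y(z')}{z-z'}\qquad\text{if }n=n(x,y)\ge0,
\]
and $\tG(x,y)=G(x,y)$ otherwise. This kernel is bounded and antisymmetric, and it equals $G(x,y)$ whenever $n(x,y)<n_0$. If $B$ and $B'$ are far, then $n(x,y)$ is constant on $B\times B'$ and at least equal to their level. The restriction property then gives
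\begin{equation}\label{eq:lowrank}
\tG|_{B\times B'}\in V_B\otimes V_{B'}\qquad\text{for far boxes }B,B' .
\end{equation}

\begin{prop}\label{prop:factor}
Let $I(x,x')=\int b_z(x')\,d\nu_x(z)$ and $K=\tG-IGI^{\mathsf T}$. Then $\norm{I-\Id}_w$ and $\norm K_w$ tend to $0$ as $n_0\to\infty$, uniformly in the grid.
\end{prop}

\begin{proof}
We have $b_x=\delta_x$, and $\nu_x^n-\nu_x^{n-1}$ is supported within distance $2^{n+1}$ of $x$. Hence
\[
\norm{I-\Id}_w\le C\sum_{n\ge n_0}\vartheta^{p_n}\,4^n\,\eu^{2w(2^n)},
\]
which tends to $0$ by \eqref{eq:pn}. Next, by absolute convergence,
\[
(IGI^{\mathsf T})(x,y)=\iint g(z,z')\,d\nu_x(z)\,d\nu_y(z').
\]
Let $n=\max\{n(x,y),n_0-1\}$. Since $g$ is bounded, replacing $\nu_x,\nu_y$ by $\nu_x^n,\nu_y^n$ changes this integral by at most $C\sum_{m>n}\vartheta^{p_m}$. If $n=n_0-1$, the resulting integral is $G(x,y)=\tG(x,y)$. Otherwise the supports of $\nu_x^n$ and $\nu_y^n$ are at distance at least $2^n$, and by Lemma \ref{lem:interp} the integral differs from $\tG(x,y)$ by at most $C\eu^{-2^n/4}$. In both cases $x$ and $y$ are near at level $n+1$, so that $|x-y|<10\cdot2^n$. Therefore
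\[
\norm K_w\le C\sum_{n\ge n_0-1}4^n\,\eu^{10\,w(2^n)}\Big(\eu^{-2^n/4}+\sum_{m>n}\vartheta^{p_m}\Big).
\]
This is the tail of a convergent series, by \eqref{eq:pn} and $w(r)=o(r)$.
\end{proof}

Let $\tG_n(x,y)$ be equal to $\tG(x,y)$ if $x,y$ are near at level $n$, and to $0$ otherwise. This kernel has finite range. We define $\W$ as the space of all pairs $(u,f)$ of functions on $\Z^2$ such that
\begin{equation}\label{eq:W}
(f-\tG_nu)|_B\in V_B\qquad\text{for all }n\text{ and all boxes }B\text{ of level }n .
\end{equation}
Each of these conditions involves finitely many sites, so $\W\cap\Hi_2$ is closed. By \eqref{eq:lowrank}, $\W$ contains $(u,\tG u)$ for all $u\in\ell^1$.

\begin{prop}\label{prop:graph}
Let $\delta>0$, and let $n_0$ be large enough. For almost every grid, the projection $P_1$ onto $\W\cap\Hi_2$ satisfies $\norm{P_1-P_0}_w<\delta$, and $\Ran P_1$ has a dense subspace consisting of pairs $(u,\tG u)$ with $u\in\ell^1$.
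\end{prop}

\begin{proof}
Put $J=I^{\mathsf T}$ and define $T$ on $\Hi_2$ by
\[
T(v,v')=(J^{-1}v,\ Iv'+KJ^{-1}v).
\]
By Proposition \ref{prop:factor}, $\norm{T-\Id}_w$ is small. By Lemma \ref{lem:range} with $A=TP_0$, the projection $P_1'$ onto $T\Ran P_0$ satisfies $\norm{P_1'-P_0}_w<\delta$. For $v\in\ell^1$ we have $T(v,Gv)=(u,\tG u)$ with $u=J^{-1}v\in\ell^1$. By Lemma \ref{lem:cauchy}, such pairs are dense in $\Ran P_1'$, and so $P_1'\le P_1$.

It remains to prove that $P_1'=P_1$ almost surely. We compare dimensions per site, by an amenability argument as in \cite{El}. Both projections depend measurably on the grid and are covariant under translations. On covariant families with bounded $\norm\cdot_w$, the functional $\tau(A)=\EE\tr A(0,0)$ is a trace. The idempotent $E=TP_0T^{-1}$ satisfies $EP_1'=P_1'$ and $P_1'E=E$. Hence
\[
\tau(P_1')=\tau(E)=\tau(P_0)=1 .
\]
Now fix $n\ge n_0$. By \eqref{eq:W}, the restriction to $\Lambda_L$ of an element of $\W$ is determined by the values of $u$ within distance $C2^n$ of $\Lambda_L$, together with one vector of $V_B$ for each box $B$ of level $n$ that meets $\Lambda_L$. Therefore
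\[
|\Lambda_L|\;\EE\tr P_1(0,0)=\EE\Tr(\chi_{\Lambda_L}P_1)\le\EE\rank(\chi_{\Lambda_L}P_1)\le(2L+C2^n)^2(1+p_n4^{-n}).
\]
Letting $L\to\infty$ and then $n\to\infty$, we get $\EE\tr P_1(0,0)\le1$. By covariance, all diagonal blocks of the positive operator $P_1-P_1'$ vanish almost surely, and the claim follows.
\end{proof}

\subsection{Nearest-neighbour equations}\label{sec:routing}

We first rewrite \eqref{eq:W} as a system which couples only consecutive levels. For each box $B$ we introduce unknowns $\lambda_B\in V_B$ and $\mu_B\in V_B^*$, with $\mu_{\{x\}}=u(x)$ at level $0$. Let $\mathcal J(B)$ be the set of boxes $B'$ far from $B$ such that $\hat B'$ is near $\hat B$. Consider the equations
\begin{align}
\mu_B(h)&=\sum_{B':\,\hat B'=B}\mu_{B'}(h|_{B'})\qquad(h\in V_B,\ B\text{ of level}\ge1),\label{eq:up}\\
\lambda_B&=\lambda_{\hat B}|_B+\sum_{B'\in\mathcal J(B)}(\mathrm{id}\otimes\mu_{B'})\big(\tG|_{B\times B'}\big),\label{eq:down}\\
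f(x)&=\lambda_{\{x\}}+(\tG_0u)(x).\label{eq:near}
\end{align}
They make sense by \eqref{eq:lowrank}. The kernel $\tG_{n+1}-\tG_n$ consists exactly of the blocks $\tG|_{B\times B'}$ with $B$ of level $n$ and $B'\in\mathcal J(B)$. So, by induction on the level, the equations are equivalent to
\begin{equation}\label{eq:solved}
\mu_B(h)=\sum_{y\in B}h(y)u(y),\qquad\lambda_B=(f-\tG_nu)|_B\qquad(B\text{ of level }n).
\end{equation}
Hence $(u,f)$ extends to a solution if and only if it belongs to $\W$, and the extension is unique.

We write the system in coordinates, using orthonormal bases of the spaces $V_B$. Let $q_n=p_n$ for $n\ge n_0$, and $q_n=1$ otherwise. Then the hypotheses of the next lemma hold, with $C_0$ depending on $n_0$.

\begin{lemma}[Routing]\label{lem:routing}
Let $1\le q_n\le2^n$ be integers with $\sum_nq_n2^{-n}<\infty$. Consider a homogeneous linear system whose scalar unknowns and equations are attached to the boxes of a dyadic grid, at most $C_0q_n$ of each to a box of level $n$, where $C_0$ is an integer. Suppose that an equation attached to a box of level $n$ involves only unknowns attached to boxes of level $n-1$, $n$ or $n+1$, within $\ell^\infty$-distance $6\cdot2^n$. Then there is a second system such that:
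\begin{enumerate}
\item[(i)] its unknowns are attached to sites, and each equation involves one site or two adjacent sites;
\item[(ii)] the numbers of unknowns and of equations per site are bounded;
\item[(iii)] it contains each original unknown, at a site of its box, and forgetting the other unknowns is a bijection between the two solution spaces.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose $2^n$-periodic sets $S_n\subset\Z$ with $q_n$ elements per period. Given $S_0,\dots,S_{n-1}$, let $S_n$ consist of $q_n$ residue classes modulo $2^n$ on which $\sum_{m<n}\chi_{S_m}$ is smallest. By induction, $\sum_{m\le n}\chi_{S_m}$ takes at most two values, and they are consecutive. Comparing with its mean value, we get
\begin{equation}\label{eq:load}
\sum_n\chi_{S_n}\le1+\sum_nq_n2^{-n}<\infty .
\end{equation}

A box $B$ of level $n$ is crossed by $q_n$ rows with ordinate in $S_n$, and by $q_n$ columns with abscissa in $S_n$. Assign each unknown attached to $B$ to one of these rows, and each equation to one of these columns, with at most $C_0$ on each row or column. The \emph{wire} of an unknown or of an equation is the part of its row or column within distance $20\cdot2^n$ of $B$. If an unknown appears in an equation, their wires cross. At most $CC_0(\chi_{S_n}(x_1)+\chi_{S_n}(x_2))$ wires of level $n$ pass through a site $x$. By \eqref{eq:load}, the total number of wires through a site is bounded.

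Put a copy of each unknown on each site of its wire, and impose that adjacent copies are equal. One copy located in its box is identified with the unknown itself. Next consider an equation, whose wire has consecutive sites $y_1,\dots,y_m$. Write it as $\sum_j\ell_j=0$, where $\ell_j$ collects the terms whose wires cross at $y_j$, expressed through the copies at $y_j$. Introduce an unknown $t_j$ at $y_j$, and replace the equation by
\[
t_1=\ell_1,\qquad t_j=t_{j-1}+\ell_j\quad(2\le j\le m),\qquad t_m=0 .
\]
The new system has the three stated properties.
\end{proof}

\begin{prop}\label{prop:model}
For every admissible weight $w$ and every $\delta>0$, there are $N_1$ and a projection $Q$ on $\Hi_2\oplus\Hi_{N_1}$ such that $\norm{Q-(\Id-P_0)\oplus\Id}_w<\delta$, and such that $Q$ admits a CWS whose elements are supported on at most two adjacent sites.
\end{prop}

\begin{proof}
Choose $n_0$ and a grid as in Proposition \ref{prop:graph}, with $\norm{P_1-P_0}_w$ sufficiently small. Apply Lemma \ref{lem:routing} to \eqref{eq:up}--\eqref{eq:near}. Besides $u(x)$ and $f(x)$, the new system has at most $N_1$ unknowns at each site $x$. We add unknowns, each set equal to zero by a new equation, so that there are exactly $N_1$.

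On a solution, by \eqref{eq:solved}, the additional unknowns on wires of level $n$ are the components of $\Xi_n(u,f)$, for a matrix $\Xi_n:\Hi_2\to\Hi_{N_1}$. This matrix has range $O(2^n)$ and entries bounded by a constant depending on $n$. Thus $\norm{\Xi_n}_w<\infty$. Rescale these unknowns by a factor $\varepsilon_n>0$, chosen so that $\Xi=\sum_n\varepsilon_n\Xi_n$ has arbitrarily small norm $\norm\Xi_w$. The rescaling changes the coefficients of the equations, but not their supports.

The square-summable solutions of the rescaled system are exactly the vectors $(\psi,\Xi\psi)$ with $\psi\in\W\cap\Hi_2=\Ran P_1$. Apply Lemma \ref{lem:range} to $A\psi=(P_1\psi,\Xi P_1\psi)$. It shows that the projection $\Pi$ onto the solution space satisfies $\norm{\Pi-P_0\oplus0}_w<\delta$. Set $Q=\Id-\Pi$. Its range is the closed span of the complex conjugates of the coefficient vectors of the equations. By parts (i) and (ii) of Lemma \ref{lem:routing}, these vectors contain a CWS as claimed.
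\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $Q_0$, acting on $\Hi_{N_0}$ with $N_0=2|C(P)|$, be the direct sum of $|C(P)|$ copies of $\Id-P_0$ or of its complex conjugate, chosen so that $C(Q_0)=C(P)$. Let $\eta>0$. By Proposition \ref{prop:model}, there is a projection $Q$ on $\Hi_{N_0}\oplus\Hi_{N_2}$, for some $N_2$, which admits a CWS and satisfies $\norm{Q-Q_0\oplus\Id}_w<\eta$. If $C(P)=0$, these summands are absent.

The projection $P\oplus(\Id-Q_0)$ has zero Chern character. Let $\{\psi_\alpha\}$ be the basis of its range given by Theorem \ref{thm:bols}, with the centres $x_\alpha$ moved to nearest lattice sites. Each $\psi_\alpha$ has half of its squared norm within a fixed distance of $x_\alpha$. By Bessel's inequality, a site is then the centre of at most $m$ basis vectors, for some finite $m$.

Define $W$ on $\Hi_m$ by sending $\delta_x\otimes e_j$ to the $j$-th basis vector centred at $x$, or to $0$ if there is none. We regard $W$ as a map into $\Hi_N\oplus\Hi_{N_0}\oplus\Hi_{N_2}$. It is an exponentially localized partial isometry, and
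\[
WW^*+0\oplus Q_0\oplus\Id=P\oplus\Id\oplus\Id .
\]
Let $W_R$ be obtained from $W$ by deleting the blocks with $|x-y|>R$, where $R$ is so large that $\norm{W_R-W}_w<\eta$. Consider the operator
\[
A(\xi,\psi)=W_R\xi+0\oplus Q\psi,\qquad\xi\in\Hi_m,\quad\psi\in\Hi_{N_0}\oplus\Hi_{N_2}.
\]
Then $\norm{AA^*-P\oplus\Id\oplus\Id}_w=O(\eta)$. The ranges of $W$ and of $0\oplus Q_0\oplus\Id$ are orthogonal, so $A^*A$ is within $O(\eta)$ of the projection $W^*W\oplus Q$. Moreover, $A$ vanishes on the kernel of this projection. For small $\eta$, Lemma \ref{lem:range} shows that the projection $\tP$ onto $\Ran A$ satisfies the required estimate, with $N'=N_0+N_2$. Finally, $\Ran A$ is the closed span of the columns of $W_R$ and of the CWS of $Q$. \qed

\subsection{Proof of Theorem \ref{thm:nogo}}

Let $\norm{P(x,y)}\le C\eu^{-\beta|x-y|}$ and $b=\beta/2$. Write $\chi=\chi_{\Lambda_L}$, let $X$ be the multiplication by $x_1$, and let $M$ be the rank in \eqref{eq:rank}. Below, $\norm\cdot_2$ is the Hilbert--Schmidt norm, and $C,c>0$ depend only on $P$.

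\medskip\noindent\emph{Step 1: a family of tilted projections.}
For $|t|\le b$ and $s\ge0$, the idempotent
\[
E_{t,s}=\eu^{tX+s\chi}\,P\,\eu^{-tX-s\chi}
\]
is exponentially localized. The projection onto its range is $Q=Q_{t,s}=E(E+E^*-\Id)^{-1}$, where $(E+E^*-\Id)^2\ge\Id$. By the Combes--Thomas estimate, $Q$ is exponentially localized, uniformly in $L$, in $t$, and in $s$ in a bounded interval. It is smooth in $(t,s)$, so $C(Q)=C(P)$. By the resolvent identity, the blocks of $D=Q_{t,s}-Q_{t,0}$ decay exponentially away from $\Lambda_L$. This justifies the uses of cyclicity of the trace below. Differentiating $(\Id-Q)E=0$ gives
\begin{equation}\label{eq:flow}
\partial_tQ=[Q,[Q,X]],\qquad\partial_sQ=[Q,[Q,\chi]] .
\end{equation}

Let $F_{\rm in}$ and $F_{\rm out}$ be the spaces of vectors in $\Ran Q$ supported inside and outside $\Lambda_L$. Both are independent of $s$. The dimensions of $F_{\rm in}$ and of $\chi\Ran Q$ are independent of $(t,s)$, since the tilt acts on these spaces as an invertible matrix. Their difference is the number of eigenvalues of $\chi Q\chi$ in $(0,1)$. This number also equals $\rank(\chi Q(\Id-\chi))$, and the codimension of $F_{\rm in}\oplus F_{\rm out}$ in $\Ran Q$. It is therefore equal to $M$, and we obtain
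\begin{equation}\label{eq:ranks}
0\le\mathfrak n(t,s):=\Tr(\chi Q)-\dim F_{\rm in}\le M,\qquad\rank[\chi,Q]\le2M,\qquad\rank D\le2M .
\end{equation}

\medskip\noindent\emph{Step 2: two upper bounds.}
Put $Y=\iu[X,Q_{t,s}]$, $Y_0=\iu[X,Q_{t,0}]$ and $S=Y-Y_0$. Then $\norm{Y_0}\le C$ and $\rank S\le4M$. By \eqref{eq:flow}, $\partial_s\mathfrak n=\norm{[\chi,Q]}_2^2$, so that
\begin{equation}\label{eq:up1}
\int_0^\infty\norm{[\chi,Q_{t,s}]}_2^2\,ds\le M .
\end{equation}
Let $\mathfrak N(t,s)=\int_0^s\mathfrak n(t,s')\,ds'$, which lies in $[0,Ms]$. By \eqref{eq:flow}, $\Tr(\chi\,\partial_tQ)=\Tr(X\partial_sQ)$, and hence $\partial_t\mathfrak N=\Tr(XD)$. Differentiating again,
\begin{align*}
\partial_t^2\mathfrak N&=\Tr\big(X[D,[Q_{t,s},X]]+X[Q_{t,0},[D,X]]\big)\\
&=\Tr(SY+Y_0S)=\norm S_2^2+2\Tr(Y_0S)\ \ge\ \tfrac12\norm S_2^2-CM ,
\end{align*}
where we used $|\Tr(Y_0S)|\le\norm{Y_0}\sqrt{4M}\,\norm S_2$. Fix a smooth probability density $\rho$ with compact support in $(-b,b)$. Integrating by parts twice, we find
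\begin{equation}\label{eq:up2}
\int\rho(t)\norm S_2^2\,dt\le CM(1+s).
\end{equation}

\medskip\noindent\emph{Step 3: a lower bound.}
Fix $s_*<\infty$ and let $s\le s_*$. Let $\Theta$ be the indicator function of $\{x_2>L\}$, and let $\zeta$ be that of $\{|x_1|\le L/2,\ x_2>0\}$. Let $\Phi$ be the sum of the indicator functions of $\{x_1\ge a\}$ over the integers $|a|\le L/2$. Summing \eqref{eq:kubo} over $a$ gives
\[
2\pi\iu\Tr\big(Q[[\Phi,Q],[\Theta,Q]]\big)=(L+O(1))\,C(P).
\]
We compare this trace with $-\Tr(\zeta Q[[X,Q],[\chi,Q]])$. Both are sums over triples of sites $(x,x',x'')$, with terms that decay exponentially in the diameter $d$ of the triple. Suppose that the distance from $x$ to the two points $(\pm L/2,L)$ exceeds $10d$. Then either both terms vanish, or the triple straddles the upper side of $\Lambda_L$ inside the strip $|x_1|<L/2$. In the latter case $\zeta(x)=1$, and on the triple $\Phi-X$ is constant and $\chi=1-\Theta$, so the two terms agree. The remaining triples contribute $O(1)$, with a constant depending on $s_*$ but not on $L$. Since $|C(P)|\ge1$, for $L\ge L_0(s_*)$ we get
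\[
\frac L{4\pi}\le\big|\Tr\big(\zeta Q[[X,Q],[\chi,Q]]\big)\big|\le2\norm{Y\Pi}_2\norm{[\chi,Q]}_2 ,
\]
where $\Pi$ is the projection onto the range of $[\chi,Q]$. By \eqref{eq:ranks}, $\norm{Y\Pi}_2\le\norm S_2+C\sqrt M$.

\medskip\noindent\emph{Step 4: conclusion.}
Integrate the last inequality against $\rho$. The Cauchy--Schwarz inequality and \eqref{eq:up2} give
\[
L^2\le CM(1+s)\int\rho(t)\norm{[\chi,Q_{t,s}]}_2^2\,dt\qquad(0\le s\le s_*).
\]
Divide by $1+s$, integrate over $[0,s_*]$ and use \eqref{eq:up1}. We obtain $M^2\ge cL^2\log(1+s_*)$ for all $L\ge L_0(s_*)$. As $s_*$ is arbitrary, this proves \eqref{eq:rank}.

The reduced density matrix of $\omega_P$ on $\Lambda_L$ is a tensor product over the eigenmodes of $\chi P\chi$, and has rank $2^M$. For a PEPS of bond dimension $2^k$, this rank is at most $2^{k(8L+4)}$, since $8L+4$ edges leave $\Lambda_L$. The bound passes to limits, because the rank is lower semicontinuous. Hence $\omega_P$ is not a PEPS, and by Proposition \ref{prop:cws} the projection $P$ admits no CWS. \qed

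\appendix

\section{Proof of Theorem \ref{thm:pwave}}

Choose $n_0$ and a grid as in Proposition \ref{prop:graph} with $\delta=1$, such that the boxes containing the origin exhaust $\Z^2$. The last condition holds almost surely. We take $\tP=P_1$, so that $C(\tP)=\pm1$. For a box $\Lambda$ containing the origin, let
\[
\Psi_\Lambda=\exp\Big(\frac12\sum_{x,y\in\Lambda}\tG(x,y)\,c_x^*c_y^*\Big)\Omega .
\]

\medskip\noindent\emph{Convergence.}
Since $\tG$ is antisymmetric, the Bogoliubov projection $P_\Lambda$ of $\Psi_\Lambda$ is the projection onto the graph of $\chi_\Lambda\tG\chi_\Lambda$ in $\ell^2(\Lambda)\otimes\C^2$. The antiunitary map $\Gamma(u,f)=(\bar f,\bar u)$ sends this graph onto its orthogonal complement. Antisymmetry also shows that $\Gamma(u,\tG u)\perp(u',\tG u')$ for $u,u'\in\ell^1$. By Proposition \ref{prop:graph}, it follows that $\Gamma\Ran P_1\perp\Ran P_1$.

By \eqref{eq:lowrank}, the vectors in $\Ran P_\Lambda$ satisfy \eqref{eq:W} for all $B\subset\Lambda$. Let $\psi$ be finitely supported. As $\Lambda\uparrow\Z^2$, every weak limit point of $P_\Lambda\psi$ lies in $\W\cap\Hi_2=\Ran P_1$, and every weak limit point of $\psi-P_\Lambda\psi$ lies in $\Gamma\Ran P_1$. Since these spaces are orthogonal, $P_\Lambda\psi$ converges weakly to $P_1\psi$, and $\Gamma P_1\Gamma=\Id-P_1$. By Wick's rule, the states defined by $\Psi_\Lambda$ converge to the pure quasi-free state with Bogoliubov projection $P_1$.

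\medskip\noindent\emph{PEPS representation.}
Regard $u(x)=c_x^*$, for $x\in\Lambda$, as Grassmann variables. For boxes $B\subset\Lambda$, define $\mu_B$ by \eqref{eq:up}, and define
\begin{equation}\label{eq:sigma}
\sigma_B=\sum_{B'\in\mathcal J(B),\ B'\subset\Lambda}(\mathrm{id}\otimes\mu_{B'})\big(\tG|_{B\times B'}\big),
\end{equation}
with the additional term $(\tG_0\chi_\Lambda u)(x)$ when $B=\{x\}$. Then
\[
\sum_{x,y\in\Lambda}u(x)\tG(x,y)u(y)=\sum_{B\subset\Lambda}\mu_B(\sigma_B).
\]
Apply the construction of Lemma \ref{lem:routing} to the system \eqref{eq:up}, \eqref{eq:sigma}, with all wires cut off at the boundary of $\Lambda$. The crossing points lie in $\Lambda$, so nothing is lost. We assign the same row to dual coordinates of $\mu_B$ and $\sigma_B$. The quadratic form then becomes a sum of on-site terms.

Apart from $u$, the routed system has as many unknowns as equations, and it determines them uniquely from $u$. Treat these unknowns as Grassmann variables, and recall that the Grassmann delta function of a linear form is the form itself. Multiply $\exp(\frac12\sum_B\mu_B(\sigma_B))$ by the product of all the equations, and integrate over these variables. Applied to $\Omega$, the result is a non-zero multiple of $\Psi_\Lambda$.

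Every factor of the integrand involves one site or two adjacent sites, and the number of variables per site is bounded independently of $\Lambda$. Pass each variable needed at an adjacent site through an edge variable, using one more delta function, and then integrate over the site variables. Partial integration preserves the Gaussian form, so $\Psi_\Lambda$ is a Gaussian PEPS with bond dimension independent of $\Lambda$. \qed

\section{Technical results}\label{app:tech}

\begin{proof}[Proof of Lemma \ref{lem:interp}]
Let $\sigma$ be the Weierstrass sigma function of the lattice $\Z+\iu\Z$. It is entire, with simple zeros exactly at the lattice points, and $|\sigma(z)|\eu^{-\pi|z|^2/2}$ is periodic \cite[Chapter 1]{Zhu}. In particular $|\sigma'(x)|=\eu^{\pi|x|^2/2}$ for $x\in\Z^2$. For $z\notin\Z^2$, let $x_0$ be the lattice point such that $z-x_0\in[-\frac12,\frac12)^2$, and set
\[
b_z(x)=\frac{\sigma(z-x_0)}{\sigma'(x-x_0)\,(z-x)} .
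\]
For $z\in\Z^2$ set $b_z=\delta_z$. The covariance and the Gaussian bound are immediate, and they imply that $g$ is bounded.

Let $h$ be a polynomial. Apply the residue theorem to $h(\zeta)/\big((\zeta-z)\,\sigma(\zeta-x_0)\big)$, on large squares whose sides have half-integer coordinates. This gives
\begin{equation}\label{eq:reproduce}
\sum_xb_z(x)h(x)=h(z).
\end{equation}

Let $d=z-z'$ and $r=|d|\ge1$. Let $\mathfrak m$ be the image of the complex measure $b_z\otimes b_{z'}$ under the map $(x,y)\mapsto t=(x-z)-(y-z')$. Then
\[
g(z,z')=\int G(d+t,0)\,d\mathfrak m(t),\qquad\int\eu^{|t|}\,d|\mathfrak m|(t)\le C .
\]
By \eqref{eq:reproduce}, $\int h\,d\mathfrak m=h(0)$ for every polynomial $h$. We choose
\[
h(t)=\sum_{j<k}\frac{(-t)^j}{d^{\,j+1}},\qquad k=\lceil r/2\rceil ,
\]
so that $h(0)=1/d$. For $|t|\le r/2$ we have $|G(d+t,0)-h(t)|\le2\cdot2^{-k}\le2\eu^{-r/4}$. For $|t|>r/2$ we have $|G(d+t,0)|\le1$, and
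\[
|h(t)|\le\frac kr\,\max\Big\{1,\frac{|t|}r\Big\}^{k-1}\le\eu^{|t|/2}.
\]
In both cases $|G(d+t,0)-h(t)|\le2\,\eu^{-r/4}\eu^{|t|}$. Integrating against $|\mathfrak m|$ proves the lemma.
\end{proof}

\end{document}
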